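\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\pe}{\mathrel{{+}{=}}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\type}{\mathsf{X}}

\title{High-Dimensional Expanders from Finite Simple Groups}
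\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $d\ge 2$ and $\lambda>0$. We show that every alternating or symmetric group acts simply transitively on the top-dimensional faces of a $d$-dimensional $\lambda$-spectral high-dimensional expander whose degree is bounded in terms of $d$ and $\lambda$. The same holds for every finite simple group of Lie type of rank at least $d$, twisted or not, with a degree bound that depends in addition only on the characteristic. We also show that neither the condition on the rank nor the dependence on the characteristic can be removed. This extends the main theorem of O'Donnell and Pratt (CCC 2022) and answers their question about symmetric and alternating groups. As a consequence, a single group with property~(T) maps onto all alternating groups.
\end{abstract}

\section{Introduction}

The following statement was conjectured by Babai, Kantor, and Lubotzky~\cite{BKL89}, and its proof took more than twenty years.

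\begin{theorem}\label{thm:BKL}
\textnormal{(\cite{Kas07,KLN06,BGT11}.)} The nonabelian finite simple groups have generating sets of bounded size whose Cayley graphs have spectral gap bounded away from zero.
\end{theorem}

High-dimensional expanders (HDXs) are simplicial complexes all of whose links are good expander graphs. Examples of bounded degree are much scarcer than expander graphs. The first came from Bruhat--Tits buildings (see~\cite{LSV05}), and Kaufman and Oppenheim~\cite{KO18} later gave an elementary construction using cosets in matrix groups. Both are highly symmetric, which raises the question of which finite simple groups can supply the symmetry.

\subsection{Our goal}

O'Donnell and Pratt~\cite{OP22} proposed a high-dimensional version of Theorem~\ref{thm:BKL}, in which the group is transitive on maximal faces and $\lambda$ is arbitrarily small. We use the following form of it.

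\begin{definition}
A finite group is \emph{$(d,\lambda,\Delta)$-expanding} if it has a type-preserving action, simply transitive on maximal faces, on a $(d+1)$-partite $d$-dimensional $\lambda$-spectral HDX in which each vertex lies in at most $\Delta$ maximal faces.
\end{definition}

The main theorem of~\cite{OP22} treats the untwisted groups of rank exactly $d$, other than $G_2$, in characteristic $p>3$. It gives $\lambda\approx\sqrt{2/p}$, so small $\lambda$ requires large $p$. Grave de Peralta and Valentiner-Branth~\cite{GV25} added $G_2$ and replaced $p$ by the size of a fixed subfield; small $\lambda$ then requires a large common subfield. Corveleyn~\cite{Cor25} gave examples of unbounded rank in dimension $2$, namely $\SL_{4k}(\F_q)$ and $\mathrm{Sp}_{4k}(\F_q)$ with $q$ odd and fixed and $k$ prime.

The case of symmetric and alternating groups was posed as an open question in~\cite{OP22}. The closest results are those of Caprace and Kassabov~\cite{CK23} and of Bartholdi and Kassabov~\cite{BK23}. They construct groups with property~(T), generated by subgroups with pairwise nearly orthogonal fixed spaces, that map onto $\Alt(n)$ for special degrees such as $n=p^{k}-1$.

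\paragraph{Results.} The \emph{rank} of a group of Lie type always means its twisted rank.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $\lambda>0$.
\begin{enumerate}
\item There is $\Delta=\Delta(d,\lambda)$ such that $\Alt(n)$ and $\Sym(n)$ are $(d,\lambda,\Delta)$-expanding for all $n\ge5$.
\item For every prime $p$ there is $\Delta=\Delta(d,\lambda,p)$ such that every finite simple group of Lie type of characteristic $p$ and rank at least $d$ is $(d,\lambda,\Delta)$-expanding.
\end{enumerate}
\end{theorem}

For example, part~2 gives arbitrarily small $\lambda$ for $\SL_n(\F_2)$ as $n\to\infty$, and for $G_2(2^m)$ as $m\to\infty$ through primes. Both restrictions in part~2 are needed, even if the action is only required to be transitive.

\begin{theorem}\label{thm:no}
Fix $d\ge 2$ and a Lie type $\type$ of rank $r$. Call a group \emph{$(\lambda,\Delta)$-admissible} if it has a faithful type-preserving action, transitive on maximal faces, on a $(d+1)$-partite $d$-dimensional $\lambda$-spectral HDX in which each vertex lies in at most $\Delta$ maximal faces.
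\begin{enumerate}
\item There is $\lambda>0$ such that, for each $\Delta$, the $(\lambda,\Delta)$-admissible simple groups of type $\type$ have bounded characteristic.
\item If $r<d$, then for each $p$ there is $\lambda>0$ such that, for each $\Delta$, the simple group $\type(p^m)$ is $(\lambda,\Delta)$-admissible for only finitely many primes $m$.
\end{enumerate}
\end{theorem}

Thus the simple groups of a given type and characteristic yield bounded-degree $d$-dimensional HDXs for every $\lambda>0$ if and only if their rank is at least $d$.

\begin{corollary}\label{cor:T}
There is a group with Kazhdan's property~\textnormal{(T)} that maps onto $\Alt(n)$ for every $n\ge5$.
\end{corollary}

As far as we know, this was previously available only for infinitely many $n$~\cite{KNO19,CK23,BK23}, or with the weaker property~$(\tau)$~\cite[Thm.~9.17]{EJK17}.

Our bounds on $\Delta$ are very large. Unlike~\cite{OP22}, we do not claim strong explicitness.

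\subsection{Our approach}

Our complexes are coset complexes, analyzed by trickling down as in~\cite{KO18,OP22}. To bound the links we use the tensor-square argument of Ershov, Rall, and Zhang~\cite[Thm.~4.1]{ERZ17}, which applies to nilpotent groups without small nonlinear representations. In small characteristic the difficulty is to exclude such representations. In large rank we do this by letting an auxiliary finite field act on matrix blocks. In bounded rank we replace the low-degree polynomials of~\cite{KO18,OP22} by functions on a curve that has no points of small degree.

For $\Alt(n)$ we start from polynomial transvections of a vector space, as in~\cite{CK23,BK23}. The new step is to design the transvections so that they preserve certain affine subspaces, whose sizes encode the digits of $n$. We then prove that they induce the full alternating group on the remaining $n$ points.

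\subsection{Example construction}

The simplest case is $d=2$ and $G=\SL_{3k}(\F_2)$, where $k$ is a multiple of a fixed large integer $f$. Embed the field $E=\F_{2^f}$ in $\Mat_k(\F_2)$. Choose ring generators $g_1,g_2$ of $\Mat_k(\F_2)$, and let $A$ be the additive span of $E\cup Eg_1E\cup Eg_2E$. Put
\[
K_0=\begin{bmatrix}1&A&\\&1&\\&&1\end{bmatrix},\qquad
K_1=\begin{bmatrix}1&&\\&1&A\\&&1\end{bmatrix},\qquad
K_2=\begin{bmatrix}1&&\\&1&\\A&&1\end{bmatrix}.
\]
The vertices of the complex are the cosets of the three groups $\langle K_i,K_j\rangle$. Its degree is bounded in terms of $f$, and $\lambda\to0$ as $f\to\infty$.

\subsection{Outline}

Section~\ref{sec:prelim} reduces the problem to finding suitable subgroups, and Section~\ref{sec:construct} finds them. Section~\ref{sec:no} proves Theorem~\ref{thm:no}. Section~\ref{sec:concl} completes the remaining proofs and lists some questions.

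\section{Preliminaries}\label{sec:prelim}

\subsection{High-dimensional spectral expansion}

In a pure $d$-dimensional complex, weight each edge of each link by the number of maximal faces of that link containing it. The complex is a \emph{$\lambda$-spectral HDX} if, for every face of dimension at most $d-2$ (including $\emptyset$), the random walk on the $1$-skeleton of its link has second eigenvalue at most $\lambda$.

\begin{theorem}\label{thm:trickle}
\textnormal{(\cite{Opp18}.)} Suppose that all these links are connected, and that the links of the $(d-2)$-dimensional faces have second eigenvalue at most $\eps\le1/d$. Then the complex is an $\frac{\eps}{1-(d-1)\eps}$-spectral HDX.
\end{theorem}

\subsection{Coset complexes}

For a finite subgroup $X$ and a unitary representation, let $\Pi_X$ be the orthogonal projection onto the $X$-fixed vectors. If $N=\langle X,Y\rangle$ is finite, put
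\[
\eps(X,Y)=\max\|\Pi_X\Pi_Y-\Pi_N\|,
\]
where the maximum is over the unitary representations of $N$. It is attained in the regular representation. Hence $\eps(X,Y)=\max(\lambda_2,0)$, where $\lambda_2$ is the second eigenvalue of the bipartite graph on $N/X\sqcup N/Y$ that joins intersecting cosets.

\begin{definition}
Given subgroups $K_0,\dots,K_d$ of a finite group $G$, write $K_I=\langle K_i:i\in I\rangle$. They form an \emph{$\eps$-system} if:
\begin{itemize}
\item[(S1)] they generate $G$;
\item[(S2)] $K_I\cap K_J=K_{I\cap J}$ for all proper subsets $I,J$ of $\{0,\dots,d\}$;
\item[(S3)] $\eps(K_i,K_j)\le\eps$ for all $i\ne j$.
\end{itemize}
The \emph{size} of the system is the largest $|K_I|$ with $I$ proper.
\end{definition}

The next criterion is essentially that of~\cite{KO18,OP22,GV25}.

\begin{proposition}\label{prop:system}
If $G$ has an $\eps$-system of size at most $\Delta$ and $\eps\le1/d$, then $G$ is $\big(d,\frac{\eps}{1-(d-1)\eps},\Delta\big)$-expanding.
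\end{proposition}
\begin{proof}
Let $H_i=\langle K_j:j\neq i\rangle$, and take the complex with vertex set $\bigsqcup_i G/H_i$ and maximal faces $\{gH_0,\dots,gH_d\}$. By (S2) we have $\bigcap_iH_i=1$. So the action is simply transitive, and a vertex of type $i$ lies in $|H_i|$ maximal faces. By (S1) and (S2), the link of a face whose set of missing types is $I$ is the coset complex of $K_I$ with respect to the subgroups $K_{I\setminus\{i\}}$, $i\in I$. When $|I|\ge2$ these subgroups generate $K_I$, so the link is connected. Now apply (S3) and Theorem~\ref{thm:trickle}.
\end{proof}

\begin{fact}\label{fact:center}
If the $K_I$ with $I$ proper are $p$-groups and $Z$ is a central subgroup of order prime to $p$, then an $\eps$-system in $G$ maps to an $\eps$-system in $G/Z$.
\end{fact}
\begin{proof}
If $g=zg'$ with $g,g'$ of $p$-power order and $z\in Z$, then $z=1$.
\end{proof}

The following is a form of the angle criterion for property~(T)~\cite{DJ02,EJ10}.

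\begin{fact}\label{fact:gap}
Suppose $K_0,\dots,K_d$ generate a group $\Gamma$, and each pair generates a finite group with $\eps(K_i,K_j)\le\eps<1/d$. In any unitary representation, $L=\sum_i(1-\Pi_{K_i})$ satisfies $L\ge1-d\eps$ on the orthogonal complement of the $\Gamma$-fixed vectors. In particular $\Gamma$ has property~\textnormal{(T)}.
\end{fact}
\begin{proof}
By the normal form for two projections, the nonzero spectrum of $L_{ij}=2-\Pi_{K_i}-\Pi_{K_j}$ is at least $1-\eps$. Hence $L^2=\sum_{i<j}L_{ij}^2-(d-1)L\ge(1-d\eps)L$. The kernel of $L$ is the space of $\Gamma$-fixed vectors.
\end{proof}

\subsection{Groups of Lie type}

We follow Steinberg~\cite{Ste16}. Apart from the Suzuki and Ree types, a Lie type is given by an irreducible root system $\Phi$ and a diagram automorphism $\gamma$ of order $\nu\le3$. Let $\bG$ be the simply connected Chevalley group, with root elements $x_\beta(t)$. Then $G(q)$ is the subgroup of $\bG(\F_{q^\nu})$ fixed by the composite of $\gamma$ and the $q$th power map. With finitely many exceptions, $G(q)$ modulo its center is the simple group $\type(q)$. The center has order prime to $q$.

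Let $\bar\beta$ be the orthogonal projection of $\beta\in\Phi$ onto the fixed space of $\gamma$. These projections form the relative root system $\bar\Phi$, which may be non-reduced. Its rank is the rank of the type. For $a\in\bar\Phi$, let $\bU_a$ be generated by the $x_\beta$ with $\bar\beta\in\{a,2a\}$. Among the Suzuki and Ree types, only ${}^2F_4$ has rank greater than $1$.

\section{The Construction}\label{sec:construct}

Fix $d\ge2$ and $\eps>0$. This section proves the following.

\begin{theorem}\label{thm:systems}
The following groups have $\eps$-systems of bounded size.
\begin{enumerate}
\item $\Alt(n)$ and $\Sym(n)$ for all large $n$. The threshold and the size depend only on $d,\eps$.
\item All simple classical groups of characteristic $p$ and large rank, over any finite field. The threshold and the size depend only on $d,\eps,p$.
\item $\type(p^m)$ for all large $m$, if $\type$ has rank at least $d$. The threshold and the size depend only on $d,\eps,p,\type$.
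\end{enumerate}
\end{theorem}

\subsection{Expansion of links}

\begin{definition}
A pair $(X,Y)$ of finite subgroups is \emph{$\rho$-robust} if, for every $W\le X$ of index at most $\rho$, the normal closure of $[W,Y]$ in $\langle X,Y\rangle$ is $[X,Y]$.
\end{definition}

Commuting pairs are robust, and robustness passes to homomorphic images. If $X$ is a $p$-group and $p>\rho$, then $(X,Y)$ is automatically $\rho$-robust.

\begin{lemma}\label{lem:link}
For every $c$ there is $\rho=\rho(c,\eps)$, independent of $p$, with the following property. Let $K,K'$ generate a finite $p$-group of nilpotency class at most $c$. Suppose they are generated by families $\mathcal X,\mathcal Y$ of subgroups such that, for all $X\in\mathcal X$ and $Y\in\mathcal Y$, one of $(X,Y)$ and $(Y,X)$ is $\rho$-robust. Then $\eps(K,K')\le\eps$.
\end{lemma}
\begin{proof}
Define $\eps_0=0$ and $\eps_j=\sqrt{\eps_{j-1}+1/h}$, with $h$ so large that $\eps_c\le\eps$. Let $\rho=(h!)^2$.

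We first show that a $\rho$-robust pair $(X,Y)$ commutes in every representation of dimension less than $h$. Replace the groups by their images. Representations of $p$-groups are monomial, so $\langle X,Y\rangle$ has an abelian subgroup $A$ of index at most $h!$. Suppose $[X,Y]\ne1$, and choose a normal subgroup $M$ of $\langle X,Y\rangle$ of index $p$ in $[X,Y]$. Modulo $M$, the commutator is a nonzero bimultiplicative map $X\times Y\to\Z/p$ that vanishes on $(X\cap A)\times(Y\cap A)$. Its left kernel $W$ therefore has index at most $|X:X\cap A|\cdot|Y:Y\cap A|\le\rho$. Since $[W,Y]\le M$, this contradicts robustness.

Next we show by induction on $j$ that $\|\Pi_K\Pi_{K'}\|\le\eps_j$ in each nontrivial irreducible representation $\pi$ of $\langle K,K'\rangle$ whose image has class at most $j$. The case $j=0$ is vacuous. If $\pi(K)$ and $\pi(K')$ commute, then $\Pi_K\Pi_{K'}=0$. Otherwise $\dim\pi\ge h$ by the first step. Let $v,v'$ be unit vectors fixed by $K,K'$ respectively. The representation $\pi\otimes\bar\pi$ has image of class at most $j-1$, and its fixed vectors are the multiples of the identity tensor. Splitting off this line gives
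\[
|\langle v,v'\rangle|^2=\langle v\otimes\bar v,\ v'\otimes\bar v'\rangle\le\frac1{\dim\pi}+\eps_{j-1}\le\eps_j^2.\qedhere
\]
\end{proof}

\subsection{Alternating and symmetric groups}

Fix a prime $p\equiv3\pmod4$ with $p>\max(\rho(4,\eps),\,3^d+1)$, and put
\[
N=3(d+1),\qquad T=p^{N+1},\qquad w=T^2+1 .
\]
In this subsection, ``bounded'' means bounded in terms of $d$ and $\eps$.

\paragraph{Expanding $n$ in digits.}
Since $\log(T-1)/\log T$ is irrational, there is a bounded $t_0$ such that every interval $[z,(1+T^{-2w})z)$ with $z>0$ contains a number $(T-1)^tT^m$ with $0\le t\le t_0$ and $m\in\Z$. Choose such $t,m$ for $z=n+T$. For large $n$ we have $m\ge t+w+2$. Define
\[
u_i=(T-1)^{\max(t+1-i,\,0)}\,T^{m+1-i}\qquad(w+1\le i\le m+1).
\]
Then $0\le(T-1)^tT^m-z<u_{w+1}$. Consecutive ratios $u_{i-1}/u_i$ are at most $T^2$, and the last three terms are $T^2,T,1$. Expand $(T-1)^tT^m-z$ greedily as $\sum c_iu_i$. Then either add $1$ to $c_m$ or add $T$ to $c_{m+1}$. Both choices give
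\begin{equation}\label{eq:digits}
n=(T-1)^tT^m-\sum_{i=w+1}^{m+1}c_iu_i,\qquad 0\le c_i\le w-1 .
\end{equation}

\paragraph{A set with $n$ points.}
Let $V$ be the $\F_p$-space with basis $e_1,\dots,e_m,e_{1'},\dots,e_{t'}$, and write $v[j]$ and $v[s']$ for coordinates. Throughout, $s$ ranges over $1,\dots,t$. A \emph{state} is a tuple $(x_1,\dots,x_N,y)\in V^{N+1}$, whose entries we call \emph{registers}. Let $\Omega_0$ be the set of states in which, for each $s$, some register is nonzero at $s'$. Thus $|\Omega_0|=(T-1)^tT^m$.

For $w+1\le i\le m+1$, let $Z_i\subseteq\F_p^w$ consist of the $c_i$ vectors $(z_0,\dots,z_{w-1})$ such that $z_0=1$, exactly one of $z_1,\dots,z_{c_i}$ equals $1$, and all other entries are $0$. It is the common zero set of
\[
z_0-1,\qquad z_a^2-z_a,\qquad z_az_b\quad(1\le a,b<w,\ a\ne b),\qquad z_1+\dots+z_{c_i}-1 .
\]
Evaluate these polynomials at $(y[i-w],\dots,y[i-1])$, pad the list with zeros, and call the results $g_{i,\ell}(y)$ for $1\le\ell\le w^2$. For $2\le i\le w$ put $g_{i,\ell}=1$.

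For $w+1\le i\le m+1$, let $B_i$ be the set of states in $\Omega_0$ such that:
\begin{itemize}
\item $x_a[j]=0$ for all $a$ and all $j<i$;
\item $x_a[s']=0$ and $y[s']=1$ for all $a$ and all $s<i$;
\item $y[j]=0$ for $j<i-w$, and $(y[i-w],\dots,y[i-1])\in Z_i$.
\end{itemize}
Then $|B_i|=c_iu_i$. The sets $B_i$ are disjoint, since on $B_i$ the least $j$ with $y[j]\neq0$ is $i-w$. By~\eqref{eq:digits}, the set $\Omega=\Omega_0\setminus\bigcup_iB_i$ has exactly $n$ points.

\paragraph{The generators.}
Let $\sigma$ be the linear map with $\sigma e_j=e_{j-1}$ (indices modulo $m$) and $\sigma e_{s'}=0$. The \emph{instructions} are the following functions $f(u,v,y)$ with values in $V$:
\begin{gather}
u,\qquad u[1]\,e_1,\qquad u[s']\,e_{s'},\qquad u[s']\,e_s; \label{eq:I1}\\
u[1]\,v,\qquad u[1]\,\sigma v; \label{eq:I2}\\
u[1]\,y,\qquad (y[s']-1)\,e_s,\qquad \sum_{j=1}^{m-w}y[j]\,e_{j+w},\qquad \sum_{j=2}^{m+1}g_{j,\ell}(y)\,u[j]\,e_{j-1}. \label{eq:I3}
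\end{gather}
In the last sum, $u[m+1]$ means $1$. There are boundedly many instructions, and each has degree at most $3$. The \emph{gates} are the permutations $x_a\pe f(x_b,x_c,y)$ with $a,b,c$ distinct, together with $y\pe x_b$. Each adds its right side to one register and leaves the others unchanged. Let $\Gamma$ be the group they generate.

\begin{lemma}
The set $\Omega$ is $\Gamma$-invariant.
\end{lemma}
\begin{proof}
If all registers vanish at $s'$, then so does every instruction. Hence $\Omega_0$ is invariant. On $B_i$, every instruction vanishes at all $j<i$ and at all $s'$ with $s<i$. For the last instruction, this holds because $u[j]=0$ for $j<i$ and $g_{i,\ell}(y)=0$. For the others it is immediate, as $u[1]=0$ on $B_i$. Finally, $y\pe x_b$ does not change the constrained coordinates of $y$. So each $B_i$ is invariant.
\end{proof}

Call $v\in V$ \emph{full} if $v[1]$ and all $v[s']$ are nonzero. Every state with a full $x$-register lies in $\Omega$.

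\begin{lemma}\label{lem:escape}
Every $\Gamma$-orbit in $\Omega$ contains a state with a full $x$-register.
\end{lemma}
\begin{proof}
The \emph{depth} of a state is the least $j$ with some $x_a[j]\ne0$, or $m+1$ if there is none. Take a state of minimal depth $i$ in the orbit, and suppose $i\ge2$. No gate lowers its depth. The instructions $u[s']e_s$ and $(y[s']-1)e_s$ then show that $x_a[s']=0$ and $y[s']=1$ for $s<i$. The third instruction in~\eqref{eq:I3} shows that $y[j]=0$ for $j<i-w$. The fourth, applied to a register $u$ with $u[i]\ne0$, shows that $g_{i,\ell}(y)=0$ for all $\ell$. Hence $i>w$ and the state lies in $B_i$, a contradiction.

So $i=1$. Using $u[1]e_1$ and $u[s']e_{s'}$, we can make $x_1$ nonzero at each of the coordinates $1,1',\dots,t'$ at which some $x$-register is nonzero. At each remaining coordinate $s'$ we have $y[s']\ne0$, so the gate $x_2\pe x_1[1]\,y$ makes $x_2[s']$ nonzero. Repeating the first step makes $x_1$ full.
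\end{proof}

The next lemma uses the commutator technique of~\cite{BC92} and~\cite{BK23}.

\begin{lemma}\label{lem:program}
Let $I$ be a set of registers that contains $x_b$ and omits at least three $x$-registers. Let $f:V^I\to V$ be any function that vanishes whenever $x_b$ is not full. Then $\Gamma$ contains $z\pe f$ for every register $z\notin I$.
\end{lemma}
\begin{proof}
Let $\cT$ be the $\F_p$-space of functions $f$ on $V^I$ such that $\Gamma$ contains $x_a\pe f$ for all $x_a\notin I$. It contains each $x$-register in $I$, and it contains $x_b[1]y$ if $y\in I$.

For a linear instruction $L$ in~\eqref{eq:I1}, the commutator of $x_a\pe L(x_{a'})$ with $x_{a'}\pe f$ is $x_a\pe\pm L(f)$. For a bilinear instruction $\beta$ in~\eqref{eq:I2}, the iterated commutator of $x_a\pe\beta(x_{a'},x_{a''})$ with $x_{a'}\pe f$ and $x_{a''}\pe f'$ is $x_a\pe\pm\beta(f,f')$. So $\cT$ is closed under the operations~\eqref{eq:I1} and~\eqref{eq:I2}.

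Write $\kappa=x_b[1]$, and let $\cR$ be the space of scalar functions $g$ with $ge_1\in\cT$. It contains $\kappa$, and the instruction $u[1]v$ shows that it is closed under products. If $f\in\cT$, then $\kappa\,\sigma f\in\cT$ and $f[s']e_s\in\cT$. Hence every coordinate of $f$, multiplied by some power of $\kappa$, lies in $\cR$. It follows that $\kappa^{p-1}\xi\in\cR$ for each coordinate $\xi$ of each register in $I$. Therefore $\cR$ contains all functions supported on $\{\kappa\ne0\}$.

Let $g$ be such a function. Applying $f\mapsto\kappa\,\sigma f$ repeatedly to $\kappa^{-k}ge_1$, for suitable $k$, gives $ge_j\in\cT$ for every $j$. Applying $u[1]v$ to $ge_1$ and $x_b[s']e_{s'}$ gives $g\,x_b[s']\,e_{s'}\in\cT$. These functions span a space containing every $f$ in the statement. For $z=y$, take one more commutator, with $y\pe x_a$.
\end{proof}

\begin{proposition}\label{prop:alt}
The group $\Gamma$ induces $\Alt(\Omega)$ on $\Omega$.
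\end{proposition}
\begin{proof}
Let $\sim$ be the equivalence relation generated by lying in the support of a common $3$-cycle of $\Gamma$. It is $\Gamma$-invariant, and $\Gamma$ contains the alternating group of each class.

Let $\omega$ be a state with $x_b$ full, let $z\ne x_b$ be a register, and let $0\ne v\in V$. Since $N\ge7$, there are disjoint sets of registers $E_1\ni z$ and $E_2$, each avoiding $x_b$ and containing three $x$-registers. Let $h_1$ add $v$ to $z$ on the states that agree with $\omega$ outside $E_1$, and fix all other states. Define $h_2$ likewise, using $E_2$ and one of its registers. Both lie in $\Gamma$ by Lemma~\ref{lem:program}, and their supports meet only in $\omega$. So a commutator of $h_1$ and $h_2$ is a $3$-cycle on $\{\omega,h_1\omega,h_2\omega\}$.

Hence, while one $x$-register is full, we can change the other registers freely without leaving the class. So all states with a full $x$-register lie in a single class $\mathcal C$. A gate changes only one register, so it sends a state whose $x$-registers are all full into $\mathcal C$. Thus $\mathcal C$ is $\Gamma$-invariant, and Lemma~\ref{lem:escape} gives $\mathcal C=\Omega$. The gates have odd order, so they act by even permutations.
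\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:systems}, part 1]
Give the $x$-registers \emph{grades} in $\Z/(d+1)$, three of each grade, and give $y$ grade $1$. Let $K_i$ be generated by the gates that change a register of grade $i$ and read only registers of grade $i+1$. It is an elementary abelian $p$-group of bounded order.

\emph{Generation.} The gates $x_a\pe x_b$ in the groups $K_i$ generate $\SL_N(\F_p)$, which contains the even permutations of the $x$-registers. These conjugate every gate into $K_0$ or $K_1$. So the $K_i$ generate $\Gamma$, and Proposition~\ref{prop:alt} gives (S1) for their images in $\Alt(\Omega)$.

\emph{Size.} The groups $K_i$ and $K_j$ commute unless $j=i\pm1$. For a proper cyclic interval $[a,b]$, the group $K_{[a,b]}$ is an extension of $K_{[a+1,b]}$ by the elementary abelian group generated by the $K_{[a+1,b]}$-conjugates of $K_a$. By induction, each $K_I$ with $I$ proper is a $p$-group of bounded order, consisting of polynomial maps of degree at most $3^d$.

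\emph{Expansion.} Let $h$ be a polynomial in the registers of grades $i+1$ and $i+2$. Commuting the map that adds $h$ to grade $i$ with an element of $K_{i+1}$ lowers the degree of $h$ in the registers of grade $i+1$. So $\langle K_i,K_{i+1}\rangle$ has class at most $4$. Since $p>\rho(4,\eps)$, Lemma~\ref{lem:link} gives (S3).

\emph{Intersections.} Suppose $g\in K_I$ and $g'\in K_J$ agree on $\Omega$. Then they agree on the product set $\{x_1\text{ full}\}$, whose factors have at least $p-1>3^d$ elements, so $g=g'$. This element changes only the grades in $I\cap J$. Let $C=[a,b]$ be a maximal cyclic interval in $I\cap J$, and say $b+1\notin I$. On the registers with grades in $C\cup\{b+1\}$, each generator of $K_I$ acts as an element of $K_C$. Hence $g$ acts on them as some $g_C\in K_C$. The $g_C$ commute and their product is $g$. So $g\in K_{I\cap J}$, which proves (S2).

\emph{The symmetric group.} Let $\tau$ negate one $x$-register $x_*$ of grade $2$. It preserves $\Omega$. It conjugates each generator of each $K_i$ to itself or its inverse. The number of its transpositions on $\Omega$ is half the number of states in $\Omega$ with $x_*\ne0$. For the two choices leading to~\eqref{eq:digits}, these numbers differ by $(T-T/p)/2=p^N(p-1)/2$, which is odd. So we can make $\tau$ an odd permutation.

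Now replace $K_0$ by $K_0\langle\tau\rangle$. This replaces $K_I$ by $K_I\langle\tau\rangle$ whenever $0\in I$. So (S1) holds for $\Sym(\Omega)$, and (S2) follows by considering parity. The operator $\Pi_{K_0}\Pi_{K_j}-\Pi_{K_{\{0,j\}}}$ is multiplied by $\Pi_{\langle\tau\rangle}$, so (S3) persists.
\end{proof}

\subsection{Structure of the links in matrix groups}

One lemma gives (S2) and the size bound for all groups of Lie type.

\begin{lemma}\label{lem:graded}
Let $a_0,\dots,a_r$ span $\R^r$ and satisfy a linear relation with positive coefficients. Let $V$ be a finite vector space of characteristic $p$, graded by $\R^r$, with at most $c$ nonzero components. For $0\le i\le r$, let $X_i\le\GL(V)$ be generated by at most $s$ elements $g$, such that the homogeneous components of each $g-1$ have degrees in $\R_{>0}\,a_i$. Then, for proper $I,J\subset\{0,\dots,r\}$, the group $X_I=\langle X_i:i\in I\rangle$ is a $p$-group of class less than $c$, its order is bounded in terms of $p,c,r,s$, and $X_I\cap X_J=X_{I\cap J}$.
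\end{lemma}
\begin{proof}
Let $C_I$ be the cone spanned by $\{a_i:i\in I\}$. The positive relation is the only one up to scaling. So $C_I$ is simplicial, and $C_I\cap C_J=C_{I\cap J}$ is a face of it. Let $\mathfrak n_I$ be the span of the endomorphisms with degree in $C_I\setminus\{0\}$. Then $\mathfrak n_I^c=0$ and $X_I\le1+\mathfrak n_I$. This bounds the class and the exponent of $X_I$, and hence its order.

Discarding the components outside $C_{I\cap J}$ is a homomorphism $1+\mathfrak n_I\to1+\mathfrak n_{I\cap J}$ that maps $X_I$ onto $X_{I\cap J}$. It fixes each element of $X_I\cap X_J$, because $\mathfrak n_I\cap\mathfrak n_J=\mathfrak n_{I\cap J}$.
\end{proof}

\subsection{Classical groups of large rank}

\begin{proof}[Proof of Theorem~\ref{thm:systems}, part 2]
By Fact~\ref{fact:center} we may work in $G=\SL(V)$, $\mathrm{Sp}(V)$, $\mathrm{SU}(V)$, or $\Omega(V)$, where $V$ is a space over a finite field $\F$. Odd-dimensional orthogonal groups in characteristic $2$ are treated as symplectic groups.

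Let $\rho=\rho(2d+1,\eps)$ and fix $f$ with $p^f>\rho$. For a multiple $k$ of $f$, embed $E=\F_{p^f}$ in $\Mat_k(\F_p)$. The ring $\Mat_k(\F)$ has two generators $g_1,g_2$: a cyclic permutation matrix, and a primitive element of $\F$ times a diagonal matrix unit. Let $A$ be the additive span of $E\cup Eg_1E\cup Eg_2E$. Its order is at most $p^{3f^2}$.

We use the following observation. Let $X$ and $Y$ be additive groups of matrices with $XE=X$ and $EY=Y$, where products of sets denote additive spans. If $W\le X$ has index at most $\rho$, then $WE$ is an $E$-subspace of $X$ of index less than $|E|$. Hence $WE=X$, and
\begin{equation}\label{eq:balanced}
WY=WEY=XY .
\end{equation}
So two abelian groups parametrized by $X$ and $Y$, with central commutator $\pm xy$, form a $\rho$-robust pair.

\emph{The linear case.} Write $V=W_0\oplus\dots\oplus W_d\oplus R$, with each $W_i=\F^k$, $f\mid k$, and $\dim R<(d+1)f\le k$. Fix an injection $\iota:R\to\F^k$ and a surjection $\pi:\F^k\to R$. In terms of elementary block matrices, with indices modulo $d+1$, put
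\[
K_0=\langle e_{0,1}(A),\ e_{0,R}(A\iota),\ e_{R,1}(\pi A)\rangle,\qquad K_i=e_{i,i+1}(A)\quad(1\le i\le d).
\]
Give $W_0,\dots,W_d$ affinely independent degrees $\mu_i\in\R^d$, and give $R$ degree $(\mu_0+\mu_1)/2$. Lemma~\ref{lem:graded} applies with $a_i=\mu_i-\mu_{i+1}$, giving (S2) and the size bound. Two listed subgroups from different $K_i$ either commute or are covered by~\eqref{eq:balanced}. So Lemma~\ref{lem:link} gives (S3).

For (S1), let $A_{ij}$ be the set of $z$ with $e_{i,j}(z)\in\langle K_0,\dots,K_d\rangle$. Commutators give $A_{ij}A_{jl}\subseteq A_{il}$ for distinct $i,j,l$. It follows that all $A_{ij}$ contain $1$, and then that they are all the same ring. This ring contains $A$, so it is $\Mat_k(\F)$. Commutators with $e_{0,R}(\iota)$ and $e_{R,1}(\pi)$ now give all the remaining elementary block matrices.

\emph{The other cases.} Let the form satisfy $\langle u,v\rangle=\eta\,\overline{\langle v,u\rangle}$ with $\eta=\pm1$. A \emph{frame} is an ordered basis of a totally singular $k$-dimensional subspace. For frames $P=(p_i)$ and $Q=(q_j)$ that together span a totally singular $2k$-dimensional subspace, and $z\in\Mat_k(\F)$, define $S_{P,Q}(z)\in G$ by
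\[
S_{P,Q}(z)\,v=v+\sum_{i,j}\big(z_{ij}\langle v,q_j\rangle p_i-\eta\,\bar z_{ij}\langle v,p_i\rangle q_j\big).
\]
This is additive in $z$, and two such elements commute if all their frames are orthogonal. If $Q^*$ is dual to $Q$ and $P,P'$ are orthogonal to both, then
\begin{equation}\label{eq:siegel}
[S_{P,Q}(z),\,S_{Q^*,P'}(z')]=S_{P,P'}(\pm zz')
\end{equation}
whenever the right side is defined.

Take $k$ to be the largest multiple of $f$ such that $(d+2)k$ is at most the Witt index. Then $V$ is the orthogonal sum of spaces spanned by dual frames $W_i,W_i^*$, for $0\le i\le d+1$, and a space $R$ of bounded dimension. Let $M$ be spanned by $W_{d+1}$, $W_{d+1}^*$, and $R$. Choose a bounded set $\mathcal B$ of frames in $M$ that includes $W_{d+1}$ and $W_{d+1}^*$ and spans $M$. In the symplectic case, also include a frame containing $u+u^*$, where $u,u^*$ are dual vectors of $W_{d+1},W_{d+1}^*$. Put
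\begin{gather*}
K_0=\langle S_{W_0,W_1^*}(A),\ S_{W_0^*,W_1^*}(A)\rangle,\qquad K_i=S_{W_i,W_{i+1}^*}(A)\quad(0<i<d),\\
K_d=\langle S_{W_d,B}(A):B\in\mathcal B\rangle .
\end{gather*}
For $1\le i\le d$, give $W_i$ and $W_i^*$ the degrees $\mu_i$ and $-\mu_i$, where the $\mu_i$ form a basis of $\R^d$. Give their orthogonal complement degree $0$. Lemma~\ref{lem:graded} applies with the vectors $-\mu_1,\ \mu_1-\mu_2,\dots,\ \mu_{d-1}-\mu_d,\ \mu_d$. Property (S3) follows from~\eqref{eq:balanced},~\eqref{eq:siegel}, and Lemma~\ref{lem:link}.

It remains to show that $H=\langle K_0,\dots,K_d\rangle$ equals $G$. Pairs $P,Q$ of frames $W_i,W_i^*$ with different indices correspond to the roots of $D_{d+2}$. Our generators include those for the simple roots and the lowest root. Every root is reached from these by adding one at a time, with all partial sums being roots. So~\eqref{eq:siegel} gives $S_{P,Q}(1)\in H$ for all such pairs. The ring argument above then gives $S_{P,Q}(z)\in H$ for all $z$. In particular, $H$ contains $\SL(W_1\oplus W_2)$ acting in the standard way. By~\eqref{eq:siegel}, it also contains all $S_{W_1,B}(z)$ and $S_{W_1^*,B}(z)$ with $B\in\mathcal B$.

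Let $w,w^*$ be the first vectors of $W_1,W_1^*$. After conjugating by $\SL(W_1\oplus W_2)$ where needed, we see that $H$ contains the rank-one elements $S_{w,v}(c)$, for all $c\in\F$ and all $v$ in a spanning set of $\langle w,w^*\rangle^\perp$. These generate the unipotent radical of the stabilizer of $\langle w\rangle$ modulo its subgroup of transvections. That subgroup is trivial in the orthogonal case. It is generated by commutators in the unitary case and in the symplectic case with $p$ odd. In the symplectic case with $p=2$, the product $S_{w,u}(c)S_{w,u^*}(c)S_{w,u+u^*}(c)$ is the transvection with parameter $c^2$, and squaring is surjective. So $H$ contains the whole radical, and likewise for $w^*$. Two opposite unipotent radicals generate $G$.
\end{proof}

\subsection{Groups of bounded rank}

Fix a type other than ${}^2F_4$, of rank $r\ge d$. Let $a_1,\dots,a_r$ be the simple roots of $\bar\Phi$, and let $a_0$ be the projection of the lowest root of $\Phi$. Fix a faithful representation of $\bG$, of dimension $c$, graded by the projections of its weights. Let $\rho=\rho(c,\eps)$, and choose $b_0$ with $p^{b_0}>6\rho$. All curves below are smooth, projective, and geometrically connected over $\F_p$.

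\begin{lemma}\label{lem:curve}
There is a cyclic \'etale cover of curves $C'\to C$ of degree $\nu$ such that every closed point of $C$ has degree at least $b_0$.
\end{lemma}
\begin{proof}
For every $p$ and $\nu\le3$ there is an elliptic curve $C_0'$ over $\F_p$ with a rational point of order $\nu$. Let $C_0$ be its quotient by that point. Choose a prime $\ell>\max(b_0,3)$. By weak approximation, there is a monic polynomial of degree $\ell$ over $\F_p(C_0)$ that has irreducible reduction at each point of degree less than $b_0$, and is Eisenstein at one other point. It defines a cover $C\to C_0$ with no points of degree less than $b_0$. This cover is totally ramified somewhere, so $C$ is geometrically connected. Since $\gcd(\ell,\nu)=1$, so is $C'=C\times_{C_0}C_0'$.
\end{proof}

Let $F\subseteq F'$ be the two function fields, and let $\sigma$ generate the Galois group. Write $G(F)$ and $U_a(F)$ for the fixed points of $\gamma\sigma$ in $\bG(F')$ and $\bU_a(F')$. Let $D$ be a nonzero effective divisor on $C$. Let $L(nD)\subset F$ and $L'(nD)\subset F'$ be the Riemann--Roch spaces of $nD$ and of its pullback. Define the finite group
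\[
X_a(n)=U_a(F)\cap\Big\{\prod_\beta x_\beta(t_\beta)\ :\ t_\beta\in L'(knD)\text{ when }\bar\beta=ka\Big\}.
\]
The trivial bundle on $C'$ with basis $\{e_\beta:\bar\beta=a\}$ carries a semilinear action of $\gamma\sigma$, so it descends to a vector bundle $\cV_a$ on $C$. If $2a\notin\bar\Phi$, then $X_a(n)=H^0(\cV_a(nD))$. Otherwise, for large $n$, it is an extension of this group by $H^0(\cV_{2a}(2nD))$, since $H^1(\cV_{2a}(2nD))=0$.

At any geometric point of $C'$, a local trivialization of $\mathcal O(D)$ gives an evaluation map $X_a(n)\to\bU_a(\bar\F_p)$.

\begin{lemma}\label{lem:dense}
For large $n$, the following holds at every geometric point. A nonzero polynomial of degree at most $3$ in the coordinates of $\bU_a$ vanishes on less than a $1/\rho$ fraction of $X_a(n)$.
\end{lemma}
\begin{proof}
Choose $n_1$ with $\cV_a(n_1D)$ globally generated. All closed points have degree at least $b_0$. So by Riemann--Roch, for large $n$, the image $S$ of $L((n-n_1)D)$ in each residue field has at least $p^{b_0}$ elements. The image of $H^0(\cV_a(nD))$ in a fiber is then a union of translates of a grid $S\omega_1+\dots+S\omega_k$, where the $\omega_i$ form a basis of the fiber. The Schwartz--Zippel lemma bounds the fraction by $3p^{-b_0}$. If $2a$ is a root, we apply this to the two layers in turn and get $6p^{-b_0}<1/\rho$.
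\end{proof}

\begin{lemma}\label{lem:pair}
Suppose $\bar\Phi\cap(\Z a+\Z b)$ is an irreducible root system of rank $2$ with base $\{a,b\}$, and $|a|\le|b|$. Let $n$ be large, and let $n'$ be large in terms of $n$. Then $X=X_a(n)$ and $Y=X_b(n')$ form a $\rho$-robust pair. Moreover, $[X,Y]$ is the group $Q_+$ of all $\gamma\sigma$-fixed products $\prod x_\beta(t_\beta)$ over the roots with $\bar\beta=ia+jb$ and $i,j\ge1$, where $t_\beta\in L'((in+jn')D)$.
\end{lemma}
\begin{proof}
The roots $\beta$ with $\bar\beta\in\Z a+\Z b$ form a system of type $A_2$, $A_2\times A_2$, $B_2$, $G_2$, $A_3$, $A_4$, or $D_4$. Its positive roots have $i\le3$ and $j\le2$, and at most one has $j=2$. Let $\mathbf Q$ be generated by the root groups with $j\ge1$. Let $\mathbf Z$ be the root group with $j=2$, or the trivial group if there is none. Then $\mathbf Z$ is central in $\bU_a\mathbf Q$. The quotient $\mathbf Q/\mathbf Z$ is a vector space on which $\bU_a$ acts linearly, with matrix entries of degree at most $3$. Write it as $E_0\oplus E_+$, according to whether $i=0$ or $i\ge1$. Two facts hold over $\bar\F_p$ for every $p$:
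\begin{itemize}
\item[(i)] the vectors $(x-1)e$, with $x\in\bU_a$ and $e\in E_0$, span $E_+$;
\item[(ii)] if $\mathbf Z\ne1$, the commutator pairing $E_+\times E_0\to\mathbf Z$ is nonzero.
\end{itemize}
For (i), the span is stable under $\bU_a$ and the maximal torus, so it is a sum of root lines. In the simply-laced cases, each root of $E_+$ is reached from a root of $E_0$ by successively adding roots that project to $a$, and all structure constants are $\pm1$. In types $B_2$ and $G_2$ the root $b$ is long, so $x_a(t)e_b=\sum_i\pm t^ie_{ia+b}$. For (ii), the highest root is the sum of a root of $E_+$ and a root of $E_0$, with structure constant $\pm1$.

Put $\cE_0=\cV_b$ and $\cE_+=\bigoplus_{i\ge1}\cV_{ia+b}(inD)$, so that $Y=H^0(\cE_0(n'D))$. Each $x\in X$ gives a bundle map $x-1:\cE_0\to\cE_+$. Let $W\le X$ have index at most $\rho$. We claim that
\begin{equation}\label{eq:onto}
\sum_{x\in W}(x-1):\ \bigoplus_{x\in W}\cE_0\longrightarrow\cE_+
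\end{equation}
is surjective. If not, then on some geometric fiber a nonzero functional $\psi$ kills its image. By (i), there is $e\in E_0$ such that $x\mapsto\psi((x-1)e)$ is a nonzero polynomial of degree at most $3$. It vanishes on $W$, contradicting Lemma~\ref{lem:dense}.

There are finitely many $W$. By Serre vanishing, for large $n'$ each map~\eqref{eq:onto} is surjective on global sections after twisting by $n'D$. Thus $[W,Y]$ maps onto $H^0(\cE_+(n'D))$ modulo $\mathbf Z$.

If $\mathbf Z\neq 1$, then by (ii) the commutator gives a surjection from $\cE_+\otimes\cE_0$ onto the line bundle $\mathcal Z=\cV_{ia+2b}(inD)$ belonging to $\mathbf Z$. For large $n'$, the induced map
\[
H^0(\cE_+(n'D))\otimes H^0(\cE_0(n'D))\to H^0(\mathcal Z(2n'D))
\]
is surjective as well. So in all cases the normal closure of $[W,Y]$ contains $Q_+$. Conversely, the Chevalley commutator formula gives $[X,Y]\le Q_+$.
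\end{proof}

\begin{lemma}\label{lem:genF}
The groups $U_{a_0}(F),\dots,U_{a_r}(F)$ generate $G(F)$.
\end{lemma}
\begin{proof}
Let $H$ be the subgroup they generate. Letting $D$ vary in Lemma~\ref{lem:pair} shows that $\langle U_a(F),U_b(F)\rangle$ contains $U_{ia+jb}(F)$ for $i,j\ge1$. Every indivisible non-simple positive root has this form, for a base $\{a,b\}$ of a rank-two subsystem consisting of positive roots of smaller height. So $H$ contains all positive root groups.

The maximal torus $T(F)$ normalizes $H$, and $HT(F)$ contains a Borel subgroup. Hence $HT(F)$ is parabolic. It contains $U_{a_0}(F)$, so it is $G(F)$. Thus $H$ is normal and contains all root groups, and these generate $G(F)$~\cite[\S11]{Ste16}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:systems}, part 3, for types other than ${}^2F_4$]
Let $O\subset F$ be the ring of functions regular away from one closed point $\infty$. Since $r\ge2$, the arithmetic group $G(O)$ is finitely generated~\cite{Beh69}. By strong approximation~\cite{Pra77} and smoothness, it maps onto the group of points over each residue field of $O$.

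By Lemma~\ref{lem:genF}, we can choose $D$, with $\infty$ in its support, so that $G(O)\le\langle X_{a_0}(1),\dots,X_{a_r}(1)\rangle$. Order the $a_i$ by nondecreasing length, and choose integers $n_i$ that grow rapidly in this order. Any two of the $a_i$ either satisfy the hypothesis of Lemma~\ref{lem:pair} or have commuting root groups. So any two of the groups $X_{a_i}(n_i)$ form a $\rho$-robust pair in one order. None of these choices involves $m$.

By the Chebotarev density theorem for geometric covers~\cite[Ch.~9]{Ros02}, for every large $m$ there is a closed point of $C$ of degree $m$, outside $D$, whose Frobenius element is $\sigma$. Reduction at this point sends the groups $X_{a_i}(n_i)$ to subgroups $X_i$ that generate $G(p^m)$. Put $K_i=X_i$ for $i<d$ and $K_d=\langle X_d,\dots,X_r\rangle$. Lemma~\ref{lem:graded} gives (S2) and the size bound, and Lemma~\ref{lem:link} gives (S3). Fact~\ref{fact:center} finishes the proof.
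\end{proof}

\subsection{The Ree groups ${}^2F_4$}

Here $d=2$ and $q=2^m$ with $m$ odd. Let $\theta$ be the automorphism of $\F_q$ with $t^{\theta^2}=t^2$. The root groups $U_i$, for $i\in\Z/16$, point in the directions $i\pi/8$ of a plane. For odd $i$ we have $U_i=x_i(\F_q)$. For even $i$, the group $U_i$ is a Sylow $2$-subgroup of a Suzuki group, with center $y_i(\F_q)$.

We parametrize $x_i(t)$ and $y_i(t)$ as $x_\beta(t)x_{\beta'}(t^\theta)$, where $\beta$ is a short root of $F_4$ and $\beta'$ is its long partner. For odd $i$, the commutator formula of $F_4$ gives the following relations (cf.~\cite{Tit83}):
\begin{align}
[x_i(t),x_{i+6}(u)]&=x_{i+2}(t^\theta u)\,x_{i+4}(tu^\theta),\label{eq:R1}\\
[x_i(t),y_{i\pm5}(u)]&=y_{i\pm3}(tu),\label{eq:R2}\\
[y_{i-3}(t),y_{i+3}(u)]&=y_{i-1}(t^\theta u)\,x_i(tu)\,y_{i+1}(tu^\theta).\label{eq:R3}
\end{align}
In~\eqref{eq:R1} and~\eqref{eq:R2}, the right side commutes with both groups on the left.

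\begin{proof}[Proof of Theorem~\ref{thm:systems}, part 3, for ${}^2F_4$]
Use the $26$-dimensional representation, graded by projecting its weights to the plane. Take $\rho=\rho(26,\eps)$, and take $C$ as before with $\nu=1$. Choose $D$ of degree greater than twice the genus, so that $L(D)$ generates the coordinate ring of $C\setminus D$.

The $B_2$ case of Lemma~\ref{lem:pair} gives $n_1\ll n_2\ll n_3$ with the following property. For $i<j$ and $W\le L(n_iD)$ of index at most $\rho$,
\begin{equation}\label{eq:B2}
\mathrm{span}\{(tu,t^2u):t\in W,\ u\in L(n_jD)\}=L((n_i+n_j)D)\oplus L((2n_i+n_j)D).
\end{equation}
For large $m$, reduce at a point of degree $m$ outside $D$. Let $V_0,V_1,V_2,V_3\subseteq\F_q$ be the images of $L(D),L(n_1D),L(n_2D),L(n_3D)$. Let $B$ be the additive span of $V_3\cdot V_3^{\theta^{-1}}$, and put
\[
K_0=x_1(V_1),\qquad K_1=x_7(V_2^{\theta^{-1}}),\qquad K_2=y_{12}(B).
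\]
The directions $1,7,12$ positively span the plane, so Lemma~\ref{lem:graded} gives (S2) and the size bound.

By~\eqref{eq:R1}, we have $[x_1(t),x_7(u^{\theta^{-1}})]=x_3((t^2u)^{\theta^{-1}})\,x_5(tu)$. So~\eqref{eq:B2} shows that $(K_0,K_1)$ is robust, and that $H=\langle K_0,K_1,K_2\rangle$ contains $x_3(1)$ and $x_5(1)$. The other two pairs are robust by~\eqref{eq:R2} and the first coordinate of~\eqref{eq:B2}, applied to the appropriate factor of $B$. Hence (S3) holds.

For even $i$, let $B_i=\{u:y_i(u)\in H\}$. Applying~\eqref{eq:R2} with $x_1(1),x_3(1),x_5(1),x_7(1)$ shows that $B\subseteq B_i$ for every even $i$. If $t\in V_0$, then $t$ and $t^\theta=(t^2)^{\theta^{-1}}$ both lie in $B$. So~\eqref{eq:R3} with $u=1$ gives $x_i(V_0)\le H$ for every odd $i$. By~\eqref{eq:R2}, the $B_i$ are now all equal and closed under multiplication by $V_0$. As $V_0$ generates the ring $\F_q$, they all equal $\F_q$.

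Then~\eqref{eq:R3} gives $U_i\le H$ for odd $i$. For even $i$, the groups $y_i(\F_q)$ and $y_{i+8}(\F_q)$ generate the Suzuki group containing $U_i$, by the list of its subgroups~\cite{Suz62}. So $H$ contains every root group, which proves (S1).
\end{proof}

\section{Obstructions}\label{sec:no}

When $\lambda$ is small, passing to subgroups of small index in the $K_i$ cannot shrink the group they generate by much.

\begin{lemma}\label{lem:index}
Let $K_0,\dots,K_d$ generate a finite group $G$, with $\eps(K_i,K_j)\le\lambda$ for $i\neq j$. Let $P_i\le K_i$ have index at most $c$. If $\lambda\le1/(8d(d+1)c^{d+1})$, then $P=\langle P_0,\dots,P_d\rangle$ has index at most $2c^{d+1}$ in $G$.
\end{lemma}
\begin{proof}
Work in $\ell^2(G/P)$, and let $M=\Pi_{K_0}\cdots\Pi_{K_d}$. The commutator of any two of these projections has norm at most $2\lambda$, so $\|(1-\Pi_{K_i})M\|\le2d\lambda$. By Fact~\ref{fact:gap},
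\[
\|M-\Pi_G\|\le\frac{2d(d+1)\lambda}{1-d\lambda}\le\tfrac12c^{-(d+1)} .
\]
Let $\delta$ be the indicator of the coset $P$. Then $\langle M\delta,\delta\rangle$ is the probability that $k_0\cdots k_d\in P$ for independent uniform $k_i\in K_i$. This is at least $c^{-(d+1)}$. On the other hand, $\langle\Pi_G\delta,\delta\rangle=1/|G:P|$.
\end{proof}

The use of a Helly-type argument below is in the spirit of Farb~\cite{Far09}.

\begin{proof}[Proof of Theorem~\ref{thm:no}]
Let $G=\type(p^m)$ be $(\lambda,\Delta)$-admissible with $\lambda<1$. The adjoint representation embeds $G$ in $\GL_n(\F_{p^{\nu m}})$, where $n$ and $\nu\le3$ depend only on $\type$.

Fix a maximal face. Let $H_j$ be the stabilizer of its vertex of type $j$, and let $K_i=\bigcap_{j\ne i}H_j$. Since the links are connected, the $K_i$ generate $G$, and $\langle K_i,K_j\rangle$ is the stabilizer of the corresponding $(d-2)$-dimensional face. Hence $\eps(K_i,K_j)\le\lambda$. An element of prime order greater than $\Delta$ that fixes a vertex also fixes its neighbors, and so acts trivially. Thus all prime factors of $|H_j|$ are at most $\Delta$.

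In each part we will find subgroups $A_j\le H_j$ of index at most some $c_0$ independent of $\Delta$ and $m$. We put $P_i=K_i\cap\bigcap_{j\ne i}A_j$, which has index at most $c=c_0^d$ in $K_i$, and we choose $\lambda$ as in Lemma~\ref{lem:index}. It then suffices to show that $P=\langle P_0,\dots,P_d\rangle$ is a proper subgroup. Indeed, simplicity then gives $|G|\le(2c^{d+1})!$.

\emph{Part 1.} Suppose $p>\Delta$. Then $|H_j|$ is prime to $p$, so $H_j$ embeds in $\GL_n(\mathbb C)$. By Jordan's theorem, it has an abelian subgroup $A_j$ of index at most $c_0(n)$. Since $d\ge2$, any two of the $P_i$ lie in a common $A_j$. So $P$ is abelian, and hence proper.

\emph{Part 2.} Suppose $m>\Delta$ is prime. The eigenvalues of the elements of $H_j$ lie in a field $\F_{p^s}$, where all prime factors of $s$ are at most $\Delta$. So their characteristic polynomials have coefficients in $\F_{p^s}\cap\F_{p^{\nu m}}\subseteq\F_{p^\nu}$. The semisimplification of this representation of $H_j$ is therefore realizable over $\F_{p^\nu}$~\cite[Lem.~6.13]{DS74}. Its kernel $A_j$ is a $p$-group of index at most $c_0=|\GL_n(\F_{p^\nu})|$.

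Any $d$ of the $P_i$ lie in a common $A_j$, so they generate a $p$-group. If some $P_i$ is trivial, then $P$ is a $p$-group and we are done. Otherwise, let $F_i$ be the fixed subcomplex of $P_i$ in the Tits building of $G$, which has dimension $r-1$. The fixed subcomplex of a nontrivial $p$-subgroup is contractible~\cite{Qui78,TW91}. So every intersection of at most $d$ of the $F_i$ is contractible. If all $d+1$ had empty intersection, the nerve theorem would make their union homotopy equivalent to $S^{d-1}$. This is impossible because $r-1<d-1$. So $P$ fixes a vertex of the building, and lies in a proper parabolic subgroup.
\end{proof}

\section{Concluding}\label{sec:concl}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\eps\le1/d$ with $\eps/(1-(d-1)\eps)\le\lambda$. By Proposition~\ref{prop:system}, we need $\eps$-systems of bounded size. Part~1 of Theorem~\ref{thm:systems} covers all but finitely many alternating and symmetric groups. In characteristic $p$, part~2 covers all but finitely many Lie types. Part~3 covers all but finitely many groups of each remaining type of rank at least $d$. Each of the finitely many groups $G$ left over has the $0$-system $K_0=G$, $K_1=\dots=K_d=1$.
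\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:T}]
Take $d=2$ and $\eps=1/3$. For each $n$, take an $\eps$-system of bounded size in $\Alt(n)$, and amalgamate the three groups $\langle K_i,K_j\rangle$ along the $K_i$. The amalgam maps onto $\Alt(n)$, and it has property~(T) by Fact~\ref{fact:gap}. Since the size is bounded, only finitely many amalgams occur up to isomorphism. Their direct product has property~(T) and maps onto every $\Alt(n)$.
\end{proof}

\subsection{Further questions}

The construction of~\cite{OP22} is strongly explicit, and for fixed $d$ its degree is polynomial in $1/\lambda$. Can both properties be achieved throughout the range of Theorem~\ref{thm:main}?

Theorem~\ref{thm:no} leaves two points open. It concerns partite complexes, and we have not treated actions that permute the vertices of a face. Also, its second part rules out prime exponents $m$. When $m$ has a large fixed divisor, can twisted groups reach dimensions between their twisted and untwisted ranks?

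\end{document}
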